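\documentclass[letterpaper,11pt,abstracton]{scrartcl}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hfill$\diamond$\medskip}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}

\begin{document}

\title{Embedding General Metrics into Graphs of Bounded Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a metric space with $n$ points, and let $c$ be the least distortion with which $X$ embeds into a weighted graph of treewidth at most $k$. For every fixed $k$ we give a deterministic $n^{O(\log n)}$ time algorithm that embeds $X$ into a graph of treewidth at most $k$ with distortion $O(c^2)$. The width is not relaxed, and the distortion bound depends neither on $n$ nor on the spread of $X$. Earlier approximation algorithms for general metrics deal with trees ($k=1$); the one of B\u{a}doiu, Indyk and Sidiropoulos has distortion $(c\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the spread. We know of no previous algorithm that competes with the optimum on general metrics for any $k\ge 2$. Our algorithm guesses a balanced bag of an optimal host and groups the points that this bag cannot separate. The metric does not always reveal on which side of the bag a group lies. We show that each group either has a side that can be identified, or can be embedded on its own and attached to the bag, and that the cost of attaching does not accumulate in the recursion.
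\end{abstract}

\section{Introduction}

Let $(X,d)$ be a metric space with $n$ points, and let $G$ be a graph with positive edge lengths and shortest path distance $d_G$. A map $f:X\to V(G)$ is an \emph{embedding with distortion at most $c$} if, after the lengths of $G$ are suitably scaled,
\[
d(x,y)\le d_G(f(x),f(y))\le c\,d(x,y)\qquad\text{for all }x,y\in X .
\]
The graph $G$ may have vertices outside $f(X)$. We write $c_k(X)$ for the infimum of the distortions of embeddings of $X$ into graphs of treewidth at most $k$. Thus $c_1(X)$ measures how far $X$ is from a tree metric, and $c_2(X)$ how far it is from a series-parallel metric. The \emph{spread} $\Delta$ of $X$ is the ratio of its largest distance to its smallest nonzero distance.

A minimum spanning tree always has distortion at most $n-1$. For fixed $k$ this is the right order in the worst case, even for spanners of points in the plane \cite{brs1}. We are interested in a guarantee for each instance: if $c_k(X)$ is small, can we find a graph of treewidth $k$ into which $X$ embeds with small distortion?

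For trees, B\u{a}doiu, Indyk and Sidiropoulos \cite{bis} obtained distortion $(c_1(X)\log n)^{O(\sqrt{\log\Delta})}$ in polynomial time. Nayyeri and Raichel \cite{nr19} studied tree embeddings of doubling metrics. The related problem of finding a spanning tree of minimum dilation is NP-hard for points in the plane \cite{chl}, where a sublinear approximation ratio was obtained recently \cite{berg}. None of this applies to $k\ge2$, since the best tree can be far worse than the best graph of treewidth two. The cycle is the standard example.

Beyond trees, the known algorithms restrict the input or the host. For the metric of an \emph{unweighted} graph, the optimal distortion can be approximated when the host is outerplanar \cite{cdnrv}, has no $K_{2,t}$ minor \cite{adg}, or is a subdivision of a fixed graph \cite{cflss}. Nayyeri and Raichel \cite{nr17} approximate the best embedding into a \emph{given} graph of bounded treewidth, in time that depends on the spread, the doubling dimension and the optimal distortion. Buchin, Rehs and Scheele determine the worst-case dilation of geometric spanners of bounded treewidth \cite{brs1}, and give a $2$-approximation under the much stronger restriction of bounded treedepth \cite{brs2}.

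We treat arbitrary metrics and unknown hosts. For every fixed $k$ we find an embedding into a graph of treewidth at most $k$ with distortion $O(c_k(X)^2)$, in time $n^{O(\log n)}$. In particular, bounded optimal distortion yields bounded distortion, and the approximation ratio is never worse than $O(\sqrt n)$. The running time is quasi-polynomial. We do not obtain a polynomial time algorithm, and we do not show that the exponent $2$ is necessary.

Two ingredients are taken from earlier work. The first is Steiner point removal, due to Gupta \cite{gupta} for trees and to Chang, Conroy, Le, Milenkovi\'c, Solomon and Than \cite{spr} for minor-free graphs. It allows us to assume that the optimal host has vertex set $X$. The second is the classical balanced splitting of a tree into parts with at most two boundary nodes \cite{brent,bod88}, which we search by guessing middle nodes in the manner of Savitch \cite{savitch}.

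The difficulty is to divide the points among the parts. A guessed bag splits the points into groups, each lying on one side of the bag, but there may be exponentially many ways to assign the groups to sides. We cannot give each group its own copy of the part between two bags, because parallel copies increase the treewidth. We can, however, attach any number of graphs to a \emph{single} bag. So we try to embed each group separately and attach it to the guessed bag. The attempt is set up so that an obstruction to it identifies the true side of the group.

\section{Basic definitions and properties}

Throughout, $k\ge1$ and $n\ge k+2$; for smaller $n$ the complete graph is an isometric host. Logarithms are in base two.

A \emph{spanner} of $X$ is a graph with vertex set $X$ in which each edge $xy$ has length $d(x,y)$. Its \emph{dilation} is the maximum of $d_G(x,y)/d(x,y)$ over $x\ne y$. Let $t_k(X)$ be the least dilation of a spanner of treewidth at most $k$. A minimum spanning tree shows that $t_k(X)\le n-1$.

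\begin{theorem}[Steiner point removal \cite{spr}]\label{spr}
Let $G$ be an edge-weighted graph with no $K_r$ minor and let $K\subseteq V(G)$. There is an edge-weighted minor $G'$ of $G$ with vertex set $K$ such that $d_G(x,y)\le d_{G'}(x,y)\le 2^{O(r\log r)}d_G(x,y)$ for all $x,y\in K$.
\end{theorem}

\begin{cor}\label{ck}
There is a number $\gamma_k=2^{O(k\log(k+1))}$ such that $t_k(X)\le\gamma_k\,c_k(X)$ for every $X$.
\end{cor}
\pf Take an embedding with distortion $c$ into a graph $G$ of treewidth at most $k$, scaled to be non-contracting. Since $G$ has no $K_{k+2}$ minor, Theorem \ref{spr} gives a minor $G'$ on the image of $X$ with $d\le d_{G'}\le\gamma_k c\,d$. Its treewidth is at most $k$. Each edge $xy$ of $G'$ has length at least $d(x,y)$, and lowering that length to $d(x,y)$ gives a spanner of dilation at most $\gamma_kc$. \qed

The graphs that we construct may contain several copies of a point of $X$.

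\begin{dfn}[host]
A \emph{host} is a graph $G$ together with a tree decomposition of width at most $k$ and a labelling $\ell:V(G)\to X$, such that each edge $pp'$ has length $d(\ell(p),\ell(p'))>0$. For a $(k+1)$-set $A\subseteq X$, an \emph{$A$-bag} is a bag of the decomposition that is a clique of $G$ and is mapped bijectively onto $A$ by $\ell$.
\end{dfn}

Suppose we have several disjoint hosts, each with a chosen $M$-bag for the same set $M$. To \emph{glue} them, we identify the vertices of the chosen bags that have equal labels, and merge parallel edges.

\begin{lemma}\label{host}
In every host, $d_G(p,p')\ge d(\ell(p),\ell(p'))$. The result of gluing hosts is a host, and it contains each of them as a subgraph, with the same bags.
\end{lemma}
\pf The inequality is the triangle inequality applied along a path. For gluing, add a new node whose bag is the common copy of $M$, and join it to the chosen node of each decomposition. This is a tree decomposition of width at most $k$. No two vertices of the same host are identified, and merged edges have equal lengths. \qed

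From now on we fix a parameter $c$ with $1\le c\le 2n$.

\begin{dfn}[links and components]
Let $M,Y\subseteq X$. Distinct points $a,a'\in Y$ are \emph{$M$-linked} if
\[
d(a,w)+d(w,a')>c\,d(a,a')\qquad\text{for every }w\in M .
\]
The \emph{$M$-components} of $Y$ are the vertex sets of the connected components of the graph of $M$-linked pairs in $Y$.
\end{dfn}

A point of $Y\cap M$ is linked to no other point, so it forms an $M$-component by itself.

\section{The embedding algorithm}

We prove the following.

\begin{theorem}\label{main}
There is a deterministic algorithm that, given $(X,d)$, $k$ and $c$, either embeds $X$ into a graph of treewidth at most $k$ with distortion at most $8c^2$, or correctly reports that $t_k(X)>c$. It performs $2^{O(k\log^2n+k^2\log n\log\log n)}$ arithmetic operations and comparisons.
\end{theorem}

A recursive call is responsible for a part of the host that meets the rest in one or two bags. What the rest requires of this part is recorded in demands.

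\begin{dfn}[task]
An \emph{open task} consists of a $(k+1)$-set $A\subseteq X$ (the \emph{top}), a set $Y\subseteq X$ of \emph{terminals}, and, for each $a\in Y$, a list of \emph{upper demands}. An upper demand is a pair $(\lambda,b)$, where $\lambda:A\to\mathbb R_{\ge0}$ and $b\ge0$.

A \emph{closed task} has, in addition, a $(k+1)$-set $Z\subseteq X$ (the \emph{bottom}), a table $L:A\times Z\to\mathbb R_{\ge0}$, and, for each $a\in Y$, a list of \emph{lower demands} $(\lambda,b)$, where $\lambda:Z\to\mathbb R_{\ge0}$ and $b\ge0$.
\end{dfn}

One should think of a demand as coming from a vertex outside the current part. The function $\lambda$ bounds the distances from that vertex to the boundary, and $b$ is the budget for its distance to $a$. For open tasks, every clause below that mentions $Z$, $L$ or lower demands is void.

\begin{dfn}[solution]
A \emph{solution} of a task is a host $G$ with a chosen $A$-bag $\{s^\top:s\in A\}$, a chosen $Z$-bag $\{t^\bot:t\in Z\}$, and a map $f:Y\to V(G)$ with $\ell(f(a))=a$, such that the following hold.
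\begin{enumerate}
\item[(S1)] $d_G(s^\top,t^\bot)\le L(s,t)$ for all $s\in A$ and $t\in Z$.
\item[(S2)] $\min_{s\in A}\big(\lambda(s)+d_G(s^\top,f(a))\big)\le b$ for each upper demand $(\lambda,b)$ of each $a\in Y$.
\item[(S3)] $\min_{t\in Z}\big(\lambda(t)+d_G(t^\bot,f(a))\big)\le 4b$ for each lower demand $(\lambda,b)$ of each $a\in Y$.
\item[(S4)] $d_G(f(a),f(a'))\le 8c^2d(a,a')$ for all $a,a'\in Y$.
\end{enumerate}
Here $s^\top$ has label $s$ and $t^\bot$ has label $t$. The two chosen bags may overlap.
\end{dfn}

Note that upper demands must be met exactly, while lower demands are allowed a factor $4$. A lower demand may later turn into an upper demand with budget $4b$, but an upper demand never turns into a lower one. This is why the loss is incurred only once.

The \emph{trivial host} of a task is the union of the complete graphs on $A$ and on $Z$ (just the complete graph on $A$ if the task is open), with every vertex labelled by itself. When $Y\subseteq A$ we equip it with the map $f(a)=a$.

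Set
\[
H=2\lceil\log n\rceil,\qquad q=1+\frac1{2H},\qquad\text{so that }q^H<2 .
\]
A table is \emph{admissible} if its entry at each pair $(x,y)$ has the form $q^id(x,y)$, with $i\ge0$ an integer and $q^i\le2c$.

\begin{dfn}[split]
A \emph{split} of a task consists of a $(k+1)$-set $M\subseteq X$, an admissible table $L_1$ on $A\times M$ and, if the task is closed, an admissible table $L_2$ on $M\times Z$ such that
\begin{equation}\label{prod}
\min_{w\in M}\big(L_1(s,w)+L_2(w,t)\big)\le L(s,t)\qquad\text{for all }s\in A,\ t\in Z .
\end{equation}
\end{dfn}

Given a split, we move demands to $M$. For a demand $(\lambda,b)$ and $w\in M$, let
\[
\lambda^M(w)=
\begin{cases}
\min_{s\in A}\big(\lambda(s)+L_1(s,w)\big)&\text{if the demand is upper,}\\
\min_{t\in Z}\big(\lambda(t)+L_2(w,t)\big)&\text{if the demand is lower.}
\end{cases}
\]
Each terminal $a$ also receives $k+1$ \emph{new demands}, one for each $w\in M$, namely
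\[
\big(\lambda_w,\ 2c\,d(w,a)\big),\qquad\text{where }\lambda_w(x)=d(w,x)\text{ for }x\in M .
\]
The algorithm forms three kinds of subtasks. In each of them the demands of a terminal are obtained from its own demands in the current task.

\begin{itemize}
\item For an $M$-component $C$ of $Y$, the open task $\tau_C$ has top $M$ and terminals $C$. Its upper demands are the new demands, $(\lambda^M,b)$ for each upper demand $(\lambda,b)$, and $(\lambda^M,4b)$ for each lower demand $(\lambda,b)$.
\item For $Y^\up\subseteq Y$, the closed task $\tau^\up$ has top $A$, bottom $M$, table $L_1$ and terminals $Y^\up$. Its upper demands are unchanged. Its lower demands are the new demands, and $(\lambda^M,b)$ for each lower demand $(\lambda,b)$.
\item If the current task is closed, then for $Y^\dn\subseteq Y$ the closed task $\tau^\dn$ has top $M$, bottom $Z$, table $L_2$ and terminals $Y^\dn$. Its upper demands are the new demands, and $(\lambda^M,b)$ for each upper demand $(\lambda,b)$. Its lower demands are unchanged.
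\end{itemize}

\noindent\textbf{Overview of the algorithm.} We try every split. A component is sent down if one of its lower demands is exhausted before it reaches $M$. Every other component is tried on its own, as an open task to be attached at $M$. The components for which this fails are sent up. We then solve the upper and the lower task and glue everything at $M$.

\medskip
\noindent\begin{minipage}{\linewidth}
\hrule\smallskip
\textbf{Algorithm 1:} \textsc{Solve}$(\tau,h)$, for a task $\tau$ and an integer $0\le h\le H$
\smallskip\hrule
\begin{tabbing}
10:\ \ \=\quad\ \=\quad\ \=\quad\ \=\kill
1:\>\textbf{if} $Y\subseteq A$ and the trivial host is a solution of $\tau$ \textbf{then} return it.\\
2:\>\textbf{if} $h=0$ \textbf{then} fail.\\
3:\>\textbf{for} each split of $\tau$ \textbf{do}\\
4:\>\>Set $Y^\up=Y^\dn=\emptyset$.\\
5:\>\>\textbf{for} each $M$-component $C$ of $Y$ \textbf{do}\\
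6:\>\>\>\textbf{if} a point of $C$ has a lower demand $(\lambda,b)$ with $\min_{w\in M}\lambda^M(w)>b$\\
\>\>\>\>\textbf{then} add $C$ to $Y^\dn$;\\
7:\>\>\>\textbf{else} call \textsc{Solve}$(\tau_C,h-1)$. If it fails, add $C$ to $Y^\up$; otherwise keep its host.\\
8:\>\>Call \textsc{Solve}$(\tau^\up,h-1)$ and, if $\tau$ is closed, \textsc{Solve}$(\tau^\dn,h-1)$.\\
9:\>\>\textbf{if} no call at line 8 failed \textbf{then} glue the hosts from lines 7 and 8 at $M$\\
\>\>\>and return the result.\\
10:\>Fail.
\end{tabbing}
\hrule
\end{minipage}
\medskip

At line 9 we glue along the bottom bag of the solution of $\tau^\up$ and the top bags of all the other solutions. The top bag of the result is that of the solution of $\tau^\up$, and its bottom bag is that of the solution of $\tau^\dn$. Each terminal belongs to exactly one of the glued subtasks and keeps its image there.

To embed $X$, we call \textsc{Solve}$(\tau_A,H)$ for every $(k+1)$-set $A\subseteq X$, where $\tau_A$ is the open task with top $A$, terminals $X$ and no demands. We output any host that is returned. If all calls fail, we report that $t_k(X)>c$.

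\section{Example}

Let $k=1$ and $X=\{0,1,\dots,9\}$ with $d(x,y)=|x-y|$. Consider a closed task with $A=\{0,1\}$, $Z=\{8,9\}$, $L=d$ and $Y=\{2,\dots,7\}$. Suppose its upper and lower demands are the new demands that were created for $A$ and for $Z$. Take the split with $M=\{4,5\}$ and with both tables equal to $d$.

If $c=1$, the $M$-components are $\{2,3\}$, $\{4\}$, $\{5\}$ and $\{6,7\}$. The lower demand of $7$ that comes from the point $8$ has budget $2$, whereas $\min\lambda^M=3$. So $\{6,7\}$ is sent down. The upper demand of $2$ that comes from the point $1$ also has budget $2$ and $\min\lambda^M=3$. So $\tau_{\{2,3\}}$ has no solution, and $\{2,3\}$ is sent up.

If $c=3$, all $M$-components are singletons. The same lower demand of $7$ now has budget $6$, and $7$ is not sent down. One solution of $\tau_{\{7\}}$ joins $7$ to $5$ by an edge. The route from $7$ to $8$ then goes back to $M$ and has length $5$. Thus the algorithm need not reproduce the optimal host, and detours of this kind are what the factor $4$ in (S3) pays for.

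\section{Structural properties of an optimal spanner}\label{structure}

In this section and in Section \ref{complete} we assume that $t_k(X)\le c$. Fix a spanner $G^*$ of treewidth at most $k$ and dilation at most $c$. It has a tree decomposition $(T,\beta)$ with $n-k$ nodes in which every bag has exactly $k+1$ points \cite{bod96}. We add all missing edges inside the bags, which does not increase the dilation. Let $d^*$ be the distance in $G^*$. Then $d\le d^*\le c\,d$, and $d^*(x,y)=d(x,y)$ whenever $x$ and $y$ share a bag.

Let $m$ be a node of $T$ and $x\notin\beta(m)$. The nodes whose bags contain $x$ lie in one component of $T-m$, which we call the \emph{side} of $x$ at $m$. We say that $m$ \emph{separates} $x$ and $y$ unless both are outside $\beta(m)$ and have the same side.

\begin{lemma}\label{sep}
\begin{enumerate}
\item If $m$ separates $x$ and $y$, then $d^*(x,y)=d^*(x,w)+d^*(w,y)$ for some $w\in\beta(m)$.
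\item If $u,v$ are adjacent in $T$, $s\in\beta(u)$ and $t\in\beta(v)$, then $d^*(s,t)=d(s,x)+d(x,t)$ for some $x\in\beta(u)\cap\beta(v)$.
\item Let $M=\beta(m)$ and $Y\subseteq X$. Every $M$-component of $Y$ is either a single point of $M$, or is disjoint from $M$ and has all its points on one side at $m$.
\end{enumerate}
\end{lemma}
\pf By the separation property of tree decompositions, every path from $x$ to $y$ in (1) meets $\beta(m)$, and every path from $s$ to $t$ in (2) meets $\beta(u)\cap\beta(v)$. Applying this to a shortest path gives both statements. If $m$ separates distinct points $a,a'$, then (1) gives $w\in M$ with $d(a,w)+d(w,a')\le d^*(a,a')\le c\,d(a,a')$. So $a$ and $a'$ are not $M$-linked, and (3) follows. \qed

\begin{dfn}[piece]
Let $P$ be a possibly empty set of nodes of $T$, and let $u,v$ be distinct nodes outside $P$. We call $(u,P)$ an \emph{open piece} if $P\cup\{u\}$ induces a subtree in which $u$ has degree at most one. We call $(u,P,v)$ a \emph{closed piece} if $P\cup\{u,v\}$ induces a subtree in which $u$ and $v$ are leaves.

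An open piece is \emph{$h$-small} if $|P|<2^{h/2}$, and a closed piece is \emph{$h$-small} if $|P|<2^{(h-1)/2}$.
\end{dfn}

If $P\ne\emptyset$ then $P$ induces a subtree, and an $h$-small piece has $h\ge1$. For $m\in P$, let $P_u$ be the component of $P-m$ adjacent to $u$, or the empty set if $m$ is adjacent to $u$. Define $P_v$ in the same way.

\begin{lemma}\label{balance}
In an $h$-small piece with $P\neq\emptyset$ there is a node $m\in P$, lying on the path from $u$ to $v$ if the piece is closed, such that the following are $(h-1)$-small pieces:
\begin{enumerate}
\item $(u,P_u,m)$;
\item $(m,P_v,v)$, if the given piece is closed;
\item $(m,Q)$, where $Q$ is empty or is any component of $P-m$.
\end{enumerate}
\end{lemma}
\pf These are pieces by construction, so we only check their sizes. In the open case let $m$ be a centroid of $P$. Every component of $P-m$ has at most $|P|/2<2^{(h-2)/2}$ nodes, which suffices for (1) and (3).

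In the closed case let $m_1,\dots,m_r$ be the inner nodes of the path from $u$ to $v$, in order. Give $m_i$ a weight equal to the number of nodes of $P$ whose nearest node on this path is $m_i$. Let $m$ be the first $m_i$ at which the running total of the weights reaches $|P|/2$. Then $|P_u|,|P_v|\le|P|/2<2^{(h-3)/2}$, which gives (1) and (2). Finally $|Q|<|P|<2^{(h-1)/2}$, which gives (3). \qed

\section{Correctness of lines 1 and 9}

We first show that a returned host is correct, whatever splits were used to build it. This needs no assumption on $t_k(X)$.

\begin{theorem}\label{sound}
If \textsc{Solve}$(\tau,h)$ returns a host, then that host is a solution of $\tau$.
\end{theorem}
\pf We use induction on $h$. A host returned at line 1 has been tested. So let $G$ be returned at line 9. By induction the glued hosts solve their subtasks. By Lemma \ref{host}, $G$ is a host, and gluing does not increase distances. Write $\hat w$ for the vertex with label $w$ in the common $M$-bag. Condition (S1) for $\tau^\up$ and $\tau^\dn$ gives
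\begin{equation}\label{spine}
d_G(s^\top,\hat w)\le L_1(s,w),\qquad d_G(\hat w,t^\bot)\le L_2(w,t)
\end{equation}
for all $s\in A$, $w\in M$ and $t\in Z$. Together with (\ref{prod}) this proves (S1) for $\tau$.

Let $(\lambda,b)$ be an upper demand of $a$. If $a\in Y^\up$, this is also an upper demand in $\tau^\up$, and it is met there. Otherwise $(\lambda^M,b)$ is an upper demand in the subtask containing $a$, so $\lambda^M(w)+d_G(\hat w,f(a))\le b$ for some $w\in M$. Choose $s\in A$ with $\lambda^M(w)=\lambda(s)+L_1(s,w)$. By (\ref{spine}), $\lambda(s)+d_G(s^\top,f(a))\le b$. This proves (S2).

Let $(\lambda,b)$ be a lower demand of $a$. If $a\in Y^\dn$, we use (S3) for $\tau^\dn$. Otherwise
\[
\lambda^M(w)+d_G(\hat w,f(a))\le4b\qquad\text{for some }w\in M .
\]
This follows from (S3) for $\tau^\up$ if $a\in Y^\up$, and from (S2) for $\tau_C$ if $a$ lies in an attached component $C$. Choose $t\in Z$ with $\lambda^M(w)=\lambda(t)+L_2(w,t)$. By (\ref{spine}), $\lambda(t)+d_G(t^\bot,f(a))\le4b$. This proves (S3).

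It remains to prove (S4). Each terminal $a$ has its new demands in its subtask, as upper or as lower demands. Hence for each $w\in M$ there is $x\in M$ with $d(w,x)+d_G(\hat x,f(a))\le 8c\,d(w,a)$. Since the $M$-bag is a clique,
\begin{equation}\label{portal}
d_G(\hat w,f(a))\le8c\,d(w,a)\qquad\text{for all }w\in M,\ a\in Y .
\end{equation}
If $a$ and $a'$ belong to the same subtask, (S4) holds by induction. If not, they lie in different $M$-components, so some $w\in M$ satisfies $d(a,w)+d(w,a')\le c\,d(a,a')$. By (\ref{portal}),
\[
d_G(f(a),f(a'))\le8c\big(d(a,w)+d(w,a')\big)\le8c^2d(a,a') .
\]
\qed

\section{Correctness of lines 2--8 and 10}\label{complete}

We now show that the algorithm does not fail on a task that fits a piece of $T$. We keep the notation of Section \ref{structure}.

\begin{dfn}[fit]
An open (closed) task \emph{fits} an open (closed) piece \emph{at level $h$} if the piece is $h$-small, $A=\beta(u)$, $Z=\beta(v)$, and the following hold.
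\begin{enumerate}
\item[(F1)] Every terminal lies in the bag of some node of $P\cup\{u\}$.
\item[(F2)] $L(s,t)\ge q^hd^*(s,t)$ for all $s\in A$ and $t\in Z$.
\item[(F3)] Every demand $(\lambda,b)$ of a terminal $a$ satisfies $\min_x\big(\lambda(x)+2d^*(x,a)\big)\le b$, where $x$ ranges over the domain of $\lambda$.
\item[(F4)] Every lower demand $(\lambda,b)$ of a terminal $a$ satisfies $d^*(x,a)\le\lambda(x)+b/2$ for all $x$ in the domain of $\lambda$.
\end{enumerate}
\end{dfn}

For the next three lemmas, suppose that $\tau$ fits a piece with $P\ne\emptyset$ at level $h\le H$. Let $m$ be the node from Lemma \ref{balance} and let $M=\beta(m)$. Call a point outside $M$ \emph{high} if its side at $m$ contains $u$. In the closed case, call it \emph{low} if its side contains $v$. No point is both high and low. By Lemma \ref{sep}(3), an $M$-component that contains a high (low) point consists of high (low) points, and then we call the component high (low).

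\begin{lemma}\label{tables}
There is a split with this set $M$ whose tables satisfy
\begin{equation}\label{round}
q^{h-1}d^*\le L_i\le q^hd^*\le 2d^*
\end{equation}
entrywise.
\end{lemma}
\pf At a pair $(x,x)$ the entry is $0$. At a pair $(x,y)$ with $x\ne y$, take the least integer $j\ge0$ with $q^jd(x,y)\ge q^{h-1}d^*(x,y)$, and let the entry be $q^jd(x,y)$. Since $d\le d^*$, the entry is at most $q^hd^*(x,y)$. In particular $q^j\le2c$, so the tables are admissible.

In the closed case $m$ lies between $u$ and $v$, so it separates any $s\in A$ from any $t\in Z$. For the point $w$ given by Lemma \ref{sep}(1) we have $L_1(s,w)+L_2(w,t)\le q^hd^*(s,t)\le L(s,t)$, by (F2). Thus (\ref{prod}) holds. \qed

We fix this split.

\begin{lemma}\label{move}
Let $a$ be a terminal of $\tau$.
\begin{enumerate}
\item The new demands of $a$ satisfy the inequalities in (F3) and (F4).
\item If $a$ is not high and $(\lambda,b)$ is an upper demand of $a$, then $(\lambda^M,b)$ satisfies the inequality in (F3).
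\item If $a$ is not low and $(\lambda,b)$ is a lower demand of $a$, then $(\lambda^M,b)$ satisfies the inequality in (F3).
\item If $(\lambda,b)$ is a lower demand of $a$, then $(\lambda^M,b)$ satisfies the inequality in (F4).
\item If $(\lambda,b)$ is a lower demand of $a$ and $\min_{w\in M}\lambda^M(w)\le b$, then $(\lambda^M,4b)$ satisfies the inequality in (F3).
\end{enumerate}
\end{lemma}
\pf (1) Let $w\in M$ and $b=2c\,d(w,a)$. Then $d^*(w,a)\le b/2$. Since $\lambda_w(w)=0$, this gives (F3). For every $x\in M$ we have $d^*(x,a)\le d(x,w)+d^*(w,a)\le\lambda_w(x)+b/2$, which is (F4).

(2) By (F3) there is $s\in A$ with $\lambda(s)+2d^*(s,a)\le b$. The point $s$ is in $M$ or is high, and $a$ is not high. So $m$ separates them, and $d^*(s,a)=d^*(s,w)+d^*(w,a)$ for some $w\in M$. By (\ref{round}),
\[
\lambda^M(w)+2d^*(w,a)\le\lambda(s)+2d^*(s,w)+2d^*(w,a)\le b .
\]

(3) The same argument applies with $Z$ and $L_2$ in place of $A$ and $L_1$, since every point of $Z$ is in $M$ or is low.

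(4) Given $w\in M$, choose $t\in Z$ with $\lambda^M(w)=\lambda(t)+L_2(w,t)$. By (\ref{round}) and (F4),
\[
d^*(w,a)\le d^*(w,t)+d^*(t,a)\le L_2(w,t)+\lambda(t)+b/2=\lambda^M(w)+b/2 .
\]

(5) Choose $w\in M$ with $\lambda^M(w)\le b$. By (4), $\lambda^M(w)+2d^*(w,a)\le3\lambda^M(w)+b\le4b$. \qed

The next lemma is the reason why the assignment of components to sides does not have to be guessed.

\begin{lemma}\label{sides}
Let $C$ be an $M$-component of $Y$.
\begin{enumerate}
\item If $C$ is added to $Y^\dn$ at line 6, then $C$ is low.
\item If $C$ is not added to $Y^\dn$ and is not high, then $\tau_C$ fits an open piece at level $h-1$.
\end{enumerate}
\end{lemma}
\pf (1) If $C$ is not low, Lemma \ref{move}(3) shows that every lower demand $(\lambda,b)$ of a point of $C$ has $\min_w\lambda^M(w)\le b$. So the condition at line 6 does not hold.

(2) If $C$ is a single point of $M$, put $Q=\emptyset$. Otherwise all points of $C$ have the same side at $m$, and this side does not contain $u$. Since $P$ induces a subtree containing $m$, the side meets $P$ in at most one component of $P-m$. By (F1) it meets $P$ in exactly one, say $Q$, and every point of $C$ lies in the bag of a node of $Q$. In both cases $(m,Q)$ is $(h-1)$-small by Lemma \ref{balance}, and (F1) holds for $\tau_C$.

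As $\tau_C$ is open, only (F3) remains. For the new demands it is Lemma \ref{move}(1). For the demands that come from upper demands it is Lemma \ref{move}(2), because $C$ is not high. For those that come from lower demands it is Lemma \ref{move}(5), because the condition at line 6 does not hold. \qed

\begin{theorem}\label{succeeds}
If $\tau$ fits a piece at level $h\le H$, then \textsc{Solve}$(\tau,h)$ returns a host.
\end{theorem}
\pf We use induction on $h$. Suppose first that $P=\emptyset$, which is always the case when $h=0$. By (F1), $Y\subseteq A$. If the task is closed then $u$ and $v$ are adjacent. By Lemma \ref{sep}(2), all distances in the trivial host are at most the corresponding values of $d^*$. So (F2) gives (S1), (F3) gives (S2) and (S3), and $d^*\le c\,d$ gives (S4). Hence line 1 returns a host.

Now let $P\neq\emptyset$, so $h\ge1$. Unless it has already returned a host, the algorithm tries the split of Lemma \ref{tables}. By Lemma \ref{sides}(1), every point of $Y^\dn$ is low. By Lemma \ref{sides}(2) and induction, a call at line 7 can fail only if its component is high. Hence every point of $Y^\up$ is high. A high component may also be attached successfully at line 7; this only makes $Y^\up$ smaller.

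We claim that $\tau^\up$ fits $(u,P_u,m)$ at level $h-1$. This piece is $(h-1)$-small by Lemma \ref{balance}. By (F1) for $\tau$, a high terminal lies in the bag of a node of $P_u\cup\{u\}$. Condition (F2) is part of (\ref{round}). The upper demands are unchanged, so they still satisfy (F3). The lower demands satisfy (F3) and (F4) by Lemma \ref{move}(1), (3) and (4), because a high terminal is not low.

Similarly, if $\tau$ is closed then $\tau^\dn$ fits the $(h-1)$-small piece $(m,P_v,v)$ at level $h-1$. A low terminal lies in the bag of a node of $P_v$, and (F2) is part of (\ref{round}). The lower demands are unchanged. The upper demands satisfy (F3) by Lemma \ref{move}(1) and (2), because a low terminal is not high.

By induction no call at line 8 fails, and line 9 returns a host. \qed

\section{Implementation and complexity}

\noindent\textbf{Proof of Theorem \ref{main}:} If a call \textsc{Solve}$(\tau_A,H)$ returns a host, then by Theorem \ref{sound} and Lemma \ref{host} it has treewidth at most $k$ and satisfies
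\[
d(x,y)\le d_G(f(x),f(y))\le8c^2d(x,y)\qquad\text{for all }x,y\in X .
\]
Suppose that $t_k(X)\le c$. Let $u$ be a leaf of $T$ and let $P$ consist of all other nodes. Then $|P|<n\le2^{H/2}$, so $\tau_{\beta(u)}$ fits $(u,P)$ at level $H$. By Theorem \ref{succeeds} this call returns a host. Hence a report that $t_k(X)>c$ is correct.

We now count operations. Since $c\le2n$, an entry of an admissible table has $N=O(H\log n)=O(\log^2n)$ possible values. So a task has at most $n^{k+1}N^{2(k+1)^2}$ splits. Each split leads to at most $n+2$ recursive calls, and the recursion has depth at most $H=O(\log n)$. A terminal gains $k+1$ demands per level, so it never has more than $(k+1)H$ of them.

The returned hosts have polynomial size. Indeed, consider the calls whose results are used in one returned host. Each of them has at most two closed children. The open calls at any one depth have disjoint nonempty terminal sets, so there are at most $n$ of them. Thus $O(n2^H)=O(n^3)$ calls are used, and the host has $O(kn^3)$ vertices. It follows that the work per split, apart from recursive calls, is polynomial in $n$. The total number of operations is at most
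\[
n^{k+O(1)}\Big((n+2)\,n^{k+1}N^{2(k+1)^2}\Big)^{H}=2^{O(k\log^2n+k^2\log n\log\log n)} .
\]
\qed

Every value of a function $\lambda$ is a sum of at most $H+1$ input distances, each multiplied by a power of $q$ that is at most $2c$. Every budget has the form $2c\,d(w,a)$ or $8c\,d(w,a)$. So for rational input all numbers have polynomial bit length, and the spread affects only the cost of arithmetic.

\begin{cor}\label{final}
For every fixed $k$ there is a deterministic algorithm that, with $n^{O(\log n)}$ arithmetic operations and comparisons, embeds any $n$-point metric space $X$ into a graph of treewidth at most $k$ with distortion at most
\[
32\,t_k(X)^2\le32\,\gamma_k^2\,c_k(X)^2 .
\]
Within the same bound, $c_k(X)$ can be approximated, with an embedding as a witness, to a factor $O(\sqrt n)$.
\end{cor}
\pf Run the algorithm of Theorem \ref{main} with $c=1,2,4,\dots$ until it returns a host. This happens for some $c<2t_k(X)<2n$, so the distortion is at most $32\,t_k(X)^2$. The second inequality is Corollary \ref{ck}.

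For the last statement, output the better of this host and a minimum spanning tree. The distortion is at most $\min\{n,\,32\gamma_k^2c_k(X)^2\}\le\sqrt{32n}\,\gamma_k\,c_k(X)$. \qed

\end{document}
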